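\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathscr F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Vanishing shape derivatives]{Vanishing shape derivatives and failure of
local uniqueness in scattering by sound-hard and perfectly conducting obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a sound-soft obstacle and one incident plane wave, the shape derivative of
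the far field pattern is injective and the obstacle is locally determined by
the pattern. We show that both statements are false for sound-hard obstacles,
in every dimension $d\ge2$ and at every wave number. Our obstacles have
analytic boundary, finitely many components and connected exterior. For
$d\ge3$ the null space of the derivative has infinite dimension, and there is a
continuous family of Lipschitz obstacles with a common far field pattern.
Injectivity and local uniqueness also fail for perfect conductors in $\R^3$
illuminated by an electric dipole. The proof uses a pullback adapted to a
decomposition of the field into two scalar parts, which makes the Neumann
condition differentiable without loss of regularity in spaces of analytic
functions. In the plane, a second incident wave always restores the injectivity
of the derivative.
\end{abstract}

\maketitle

\section{Introduction}

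A time-harmonic plane wave that meets a bounded sound-hard obstacle
$D\subset\R^d$ produces a far field pattern $\FF(D)$. For $d=2$ the same
boundary value problem describes a perfectly conducting cylinder with the
magnetic field parallel to its axis. Newton-type methods try to recover $D$
from $\FF(D)$ by repeatedly inverting the shape derivative $\FF'(D)$, see
\cite{CK,CKreview}. Two questions are basic to their justification: is
$\FF'(D)$ injective on normal displacements, and is $\FF$ injective in a
neighborhood of $D$?

For sound-soft obstacles both answers are positive. The injectivity follows
from Kirsch's formula for the derivative \cite{Kirsch} and Holmgren's theorem.
Local uniqueness is due to Stefanov and Uhlmann \cite{SU}, see also
\cite{Gintides}. The derivative for the Neumann condition was determined by
Hettlich \cite{Hettlich} and Potthast \cite{PotthastN}, and that for the
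perfect conductor by Potthast \cite{PotthastM}. To our knowledge, the two
questions have remained open for these boundary conditions since then. For the
related impedance problem we refer to \cite{HaddarKress,KressRundell}. A
sound-hard obstacle is known to be determined by the far fields for all
incident directions \cite{KirschKress}. Among polyhedra, $d$ directions
\cite{LiuZou}, and in fact one \cite{EY}, are enough. A recent account of
results with one measurement is given in \cite{DLT}.

We answer both questions in the negative. We construct an increasing family of
analytic obstacles $D(\varepsilon)$, moving with nonzero velocity, such that
\[
 \FF(D(\varepsilon))=\FF(D(-\varepsilon))\qquad\text{for all small }\varepsilon .
\]
The incident field is a plane wave in the sound-hard case, for any $d\ge2$, and
an electric dipole in the case of a perfect conductor in $\R^3$.

The starting point is elementary. At wave number $1$, the radius of the unit
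disc can be changed without any first order effect on the scattering of the
cylindrical wave $J_1(r)e^{i\theta}$. Two obstructions separate this remark
from a statement on plane waves. First, the plane wave has to be converted into
the cylindrical one. A distant mirror does this, but only approximately.
Second, the remaining error has to be removed exactly by adjusting shapes. This
amounts to infinitely many conditions on a severely ill-posed map. They must be
posed in spaces of analytic functions, on which the usual change of variables
is not even bounded.

The second point has a parallel in the work of Costabel and Le Lou\"er \cite{CL}. They
observed that the change of variables does not respect the structure of the
electromagnetic trace space, so that shape differentiation loses regularity.
They removed the loss by splitting the field into two scalar potentials and
building the pullback on that splitting. Our construction is analogous, with a
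different splitting. Ours is the planar Hodge decomposition into a holomorphic
and an antiholomorphic part, extended to the Helmholtz equation. Our pullback
does not move the argument of the first part, and it evaluates the second part
well inside its domain of analyticity. The ordinary implicit function theorem
then applies.

Section \ref{s:prob} states the scattering problems and reduces them to a
meridian plane. Section \ref{s:mirror} studies the solution operators in that
plane and constructs the mirror. The pullback is introduced in Section
\ref{s:pull} and applied to the Neumann condition in Section \ref{s:neu}. The
main results are Theorems \ref{t:main} and \ref{t:cons} in Section
\ref{s:main}. The last section lists what we leave open.

Several ingredients are borrowed. Treating $z$ and $\bar z$ as
independent variables is the method of Lewy \cite{Lewy} and Vekua \cite{Vekua}.
The mirror is analyzed by multiple scattering equations of Foldy--Lax type
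\cite{Martin}, and the shaping of waves by clouds of small particles has been
studied by Ramm \cite{Ramm}.

A remark on terminology: as in \cite{CK}, an obstacle has a connected exterior
but may have finitely many components. Our examples do have many components.

\section{The scattering problems and their shape derivatives}\label{s:prob}

An \emph{obstacle} is a nonempty bounded open set $D\subset\R^d$ with Lipschitz
boundary $\Gamma$ such that $\R^d\setminus\overline D$ is connected. Its outer
normal is $\nu$. By a dilation and a rigid motion we normalize the wave number
to $1$ and fix the incident field. We write $J_\mu$ for the Bessel functions,
$H_\mu$ for the Hankel functions of the first kind, and $\Phi_N(|x|)$ for the
outgoing fundamental solution of $-\Delta-1$ in $\R^N$. We consider two
problems.

\smallskip\noindent
\textbf{Problem (N).} The total field satisfies $\Delta u+u=0$ outside
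$\overline D$ and $\partial_\nu u=0$ on $\Gamma$, and $u-e^{ix_d}$ satisfies
the Sommerfeld condition.

\smallskip\noindent
\textbf{Problem (M).} Here $d=3$ and $0\notin\overline D$. The total field
satisfies $\curl E=iH$, $\curl H=-iE$ outside $\overline D\cup\{0\}$ and
$\nu\times E=0$ on $\Gamma$. The incident field is
$H^{\inc}=\curl(\Phi_3e_3)$. The scattered field is smooth at $0$ and satisfies
the Silver--M\"uller condition.

\smallskip
Both problems are well posed, and $\FF(D)$ denotes the far field pattern of the
scattered wave. We use the following result of
\cite{Hettlich,PotthastN,PotthastM}. If $\Gamma$ is smooth, the far field is
differentiable with respect to smooth displacements of $\Gamma$, and the
derivative $\FF'(D)V$ depends only on the (real) normal component $V$ of the
displacement. For Problem (N) it is the far field of the outgoing solution with
Neumann datum $\Div_\Gamma(V\nabla_\Gamma u)+Vu$. By Rellich's lemma,
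\begin{equation}\label{e:ker}
 \FF'(D)V=0\iff \Div_\Gamma(V\nabla_\Gamma u)+Vu=0\ \text{ on }\Gamma .
\end{equation}

For $d\ge3$ our obstacles are obtained by rotating a planar set about the
$x_d$-axis, at a large distance $L$. We use coordinates $y\in\R^2$ with
$\rho=L+y_1>0$. We define a dimension $N$, a weight $m=m_L$, and the
\emph{lift} of a function $U(y)$ to a function $u$ of $x=(x',x_N)\in\R^N$:
\[
\begin{array}{llll}
 \text{(N), }d\ge3: & N=d, & m=(\rho/L)^{d-2}, & u(x)=U(|x'|-L,x_N),\\[2pt]
 \text{(M)}: & N=5, & m=L/\rho, & u(x)=(L/|x'|)^2\,U(|x'|-L,x_N).
\end{array}
\]
The value $L=\infty$ stands for the planar problem, with $N=2$, $m=1$ and
$u=U$. For Problem (N) with $d=2$ we use this value only. In all cases the lift
transforms
\begin{equation}\label{e:L}
 \LL_L=m^{-1}\Div(m\nabla\,\cdot\,)+1=m^{-1/2}(\Delta+1+Q_L)\,m^{1/2}
\end{equation}
into $\Delta+1$ on $\R^N$. Here $Q_L=(\frac14-\ell^2)\rho^{-2}$ with
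$\ell=(N-3)/2$, and $Q_\infty=0$. We call $U$ \emph{outgoing} if its lift
satisfies the Sommerfeld condition and, for finite $L$, is smooth across the
axis.

Problem (N) for a body of revolution is the Neumann problem for $\LL_L$. The
same is true of Problem (M). Indeed, write the lift as $u(\rho,x_5)$ and put
\[
 H(x)=u\big(|(x_1,x_2)|,x_3\big)\,(-x_2,x_1,0),\qquad E=i\curl H .
\]
Then $\Div H=0$, and $\Delta u+u=0$ in $\R^5$ gives $\Delta H+H=0$. If
$e_{\rm az}$ is the azimuthal unit vector, then
$\curl H=L^2\rho^{-1}\nabla U\times e_{\rm az}$. So $\nu\times E=0$ is
equivalent to $\partial_\nu U=0$. If $U$ is outgoing, the components of $H$
satisfy the Sommerfeld condition in $\R^3$, which is equivalent to the
Silver--M\"uller condition \cite[Chapter 6]{CK}. Since
$\Phi_5(r)=-\Phi_3'(r)/(2\pi r)$, the dipole corresponds to a multiple of
$u=\Phi_5$.

Up to a constant factor, the incident fields are therefore
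\[
 U_L^{\inc}=e^{iy_2}\ \text{ for (N)},\qquad
 U_L^{\inc}=\frac{\rho^2\,\Phi_5\big((\rho^2+y_2^2)^{1/2}\big)}{L^2\,\Phi_5(L)}
 \ \text{ for (M)}.
\]
As $L\to\infty$ they converge in $C^\infty_{\rm loc}$ to
$U^{\inc}_\infty=e^{iy\cdot\omega}$, with $\omega=e_2$ and $\omega=e_1$
respectively.

\begin{definition}
Let $K\subset\{\rho>0\}$ be a finite union of disjoint closed discs. We denote
by $v_{L,K}$ the total field for the obstacle generated by $K$. For $F\in L^2$
with compact support in $\{\rho>0\}$, we denote by $G_{L,K}F$ the outgoing
solution of $\LL_LU=-F$ outside $K$ with $\partial_\nu U=0$ on $\partial K$. If
$K$ is empty we write $G_L$.
\end{definition}

These objects exist because the lifted problems are exterior Neumann problems,
or Robin problems with a real coefficient. Their solutions are rotation
invariant by uniqueness.

\section{Solution operators and the construction of a mirror}\label{s:mirror}

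\begin{lemma}\label{l:free}
For every disc $O\subset\R^2$ we have $G_L\to G_\infty$ in
$\mathscr L(L^2(O))$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By Fourier transformation in $y_2$, the kernel of $m^{1/2}G_Lm^{-1/2}$ is
$\frac1{2\pi}\int e^{i\xi(y_2-y_2')}g_L\,d\xi$, where
\[
 g_L=\frac{i\pi}2\sqrt{\rho\rho'}\,J_\ell(\kappa\rho_<)H_\ell(\kappa\rho_>),
 \qquad g_\infty=\frac i{2\kappa}e^{i\kappa|y_1-y_1'|}.
\]
Here $\kappa=\sqrt{1-\xi^2}\in[0,1]\cup i[0,\infty)$, and $\rho_<$, $\rho_>$
are the smaller and the larger of $\rho,\rho'$. Since $\ell\ge0$, the
expansions of Bessel functions at zero and at infinity give
$|g_L|\le C/|\kappa|$ for $\rho,\rho'\in[L/2,2L]$. By Plancherel's theorem, the
frequencies $|\xi|\ge\Xi\ge2$ contribute an operator of norm $O(1/\Xi)$ on
$L^2(O)$, uniformly for large $L\le\infty$.

For fixed $\xi\ne\pm1$ and fixed $y,y'$ the same expansions give
\[
 g_L=g_\infty+c_\ell\,\kappa^{-1}e^{i\kappa(2L+y_1+y_1')}+o(1)
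\]
with a constant $c_\ell$. The function $1/|\kappa|$ is locally integrable. We
use dominated convergence and, for the middle term on $|\xi|<1$, the
Riemann--Lebesgue lemma in the variable $\kappa$. This shows that the kernels
coming from $|\xi|\le\Xi$ converge pointwise and boundedly, hence in
Hilbert--Schmidt norm. Finally $m_L\to1$ uniformly on $O$.
\end{proof}

\begin{lemma}\label{l:limit}
Fix $K$ and an open disc $O\supset K$. As $L\to\infty$,
$G_{L,K}\to G_{\infty,K}$ in $\mathscr L(L^2(O\setminus K))$ and
$v_{L,K}\to v_{\infty,K}$ in $L^2(O\setminus K)$.
\end{lemma}

\begin{proof}
Let $L_j\to\infty$, let $F_j\rightharpoonup F$ in $L^2(O\setminus K)$, and put
$U_j=G_{L_j,K}F_j$. Since $G_{\infty,K}$ is compact on $L^2(O\setminus K)$, the
first claim follows if we show that $U_j\to G_{\infty,K}F$ there. Choose discs
$O\Subset O'\Subset O''$ and $\chi\in C_c^\infty(O')$ equal to $1$ near
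$\overline O$. By uniqueness,
\begin{equation}\label{e:cut}
 (1-\chi)U_j=G_{L_j}[\LL_{L_j},\chi]U_j .
\end{equation}
Suppose that $U_j$ is bounded in $L^2(O''\setminus K)$. Caccioppoli's
inequality bounds it in $H^1(O'\setminus K)$. By \eqref{e:cut} and Lemma
\ref{l:free}, a subsequence converges weakly in $H^1(O'\setminus K)$ and
strongly in $L^2$ on bounded sets, and the limit is outgoing. The limit solves
the planar Neumann problem with source $F$, so it is $G_{\infty,K}F$. If $U_j$
were unbounded, the same argument applied to a normalized subsequence would
give a nonzero solution with source $0$, which is impossible.

For the second claim take $\chi_0\in C_c^\infty(O)$ equal to $1$ near $K$, and
write $v_{L,K}=(1-\chi_0)U_L^{\inc}-G_{L,K}[\LL_L,\chi_0]U_L^{\inc}$.
\end{proof}

A \emph{Herglotz wave} is a function
$v_\beta(y)=\int_{S^1}\beta(\sigma)e^{-iy\cdot\sigma}d\sigma$ with continuous
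$\beta$. The next theorem gives a mirror that produces such a wave
approximately, and that returns very little of what is emitted from the region
it illuminates.

\begin{theorem}\label{t:mirror}
Let $B$ be a disc centered at $0$, let $v^0$ be a Herglotz wave and let
$\delta>0$. There is a finite union $K$ of disjoint closed discs outside
$\overline B$ such that, for all sufficiently large $L\le\infty$,
\[
 \|v_{L,K}-v^0\|_{L^2(B)}<\delta,\qquad
 \|G_{L,K}-G_\infty\|_{\mathscr L(L^2(B))}<\delta .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{l:limit} it suffices to treat $L=\infty$. We write $G=G_\infty$.

\emph{Choice of the discs.} Consider the kernels $\beta$ with compact support
in the arc $\{\sigma\cdot\omega>0\}$. If a function in $L^2(B)$ is orthogonal
to the corresponding waves $v_\beta$, its Fourier transform vanishes on an arc
of the unit circle. By analyticity it vanishes on the whole circle, so the
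function is orthogonal to $v^0-e^{iy\cdot\omega}$. Hence we can fix such a
kernel with
\[
 \|e^{iy\cdot\omega}+v_\beta-v^0\|_{L^2(B)}<\delta/2 .
\]
Put
\[
 \gamma=\frac{e^{i\pi/4}}{\sqrt{8\pi}},\qquad
 b(\sigma)=-\frac{\beta(\sigma)}{\gamma\,(1+2\sigma\cdot\omega)},\qquad
 \phi(q)=|q|+q\cdot\omega,
\]
with $b=0$ off the support of $\beta$. Take a nonnegative
$\zeta\in C_c((1,2))$ with $\int\zeta(s)s^{1/2}ds=1$. For large $T$ and
$q\in\Z^2\setminus\{0\}$, with $\hat q=q/|q|$, define $r_q\ge0$ by
\begin{equation}\label{e:radii}
 \pi r_q^2=2T^{-3/2}\zeta(|q|/T)
 \Big(|b(\hat q)|+\Re\big(b(\hat q)e^{-i\phi(q)}\big)\Big).
\end{equation}
Let $K$ be the union of the closed discs with center $q$ and radius $r_q>0$.
For these $O(T^2)$ points $q$, let $B_q$ be the open disc with center $q$ and
radius $\frac14$, and let $\Omega=\bigcup B_q$.

\emph{One disc.} Let $e=\sum e_nJ_{|n|}(r)e^{in\theta}\in L^2(B_q)$ solve the
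Helmholtz equation, in polar coordinates about $q$. The disc of radius $r_q$
scatters it into
\[
 s_q=-\sum_ne_n\frac{J_{|n|}'(r_q)}{H_{|n|}'(r_q)}H_{|n|}(r)e^{in\theta}.
\]
Let $\chi(r)$ be a fixed cutoff supported in $r<\frac14$ and equal to $1$ for
$r\le\frac18$. Then $(1-\chi)s_q=G\mathcal T_qe$, where
$\mathcal T_qe=[\Delta,\chi]s_q$. For $\mu=|n|\ge1$, the power series of the
Bessel functions give
\[
 |e_n|\le C^\mu\mu!\,\|e\|_{L^2(B_q)},\quad
 \Big|\frac{J_\mu'(r_q)}{H_\mu'(r_q)}\Big|\le\frac{(Cr_q^2)^\mu}{(\mu!)^2},\quad
 \|H_\mu\|_{C^1[1/8,1/4]}\le C^\mu\mu! .
\]
For $\mu=0$ and $\mu=1$ the quotient equals $(-1)^\mu i\pi r_q^2/4+O(r_q^3)$.
Therefore $\|\mathcal T_q\|\le Cr_q^2\le CT^{-3/2}$. For
$e=e^{iy\cdot\omega}$, the terms with $|n|\le1$ give, uniformly for $y\in B$,
\begin{equation}\label{e:one}
 s_q(y)=-\gamma\pi r_q^2(1+2\hat q\cdot\omega)|q|^{-1/2}e^{i\phi(q)}
 e^{-iy\cdot\hat q}+O\big(r_q^2T^{-3/2}+r_q^3T^{-1/2}\big).
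\end{equation}

\emph{Multiple scattering.} Let $\mathcal H\subset L^2(\Omega)$ be the closed
subspace of solutions of the Helmholtz equation, and let
$\mathcal T=\bigoplus\mathcal T_q$. Define $G':L^2(\Omega)\to\mathcal H$ by
$G'F=G(1_{\Omega\setminus B_q}F)$ on $B_q$. If $U^{\rm in}$ is an incident
field and $e\in\mathcal H$ solves
\begin{equation}\label{e:FL}
 e=U^{\rm in}|_\Omega+G'\mathcal Te,
\end{equation}
then $U^{\rm in}+\sum s_q$ equals $e+s_q$ in $B_q\setminus K$. It is thus the
total field for $K$, and on $B$ it equals $U^{\rm in}+G\mathcal Te$.

By Agmon's theorem \cite{Agmon},
$\langle y\rangle^{-s}G\langle y\rangle^{-s}$ is bounded on $L^2(\R^2)$ for
$s>\frac12$. Taking $s=\frac58$ and subtracting the uniformly bounded diagonal
blocks, we get $\|G'\|\le CT^{5/4}$. Hence $\|G'\mathcal T\|\le CT^{-1/4}$, and
\eqref{e:FL} is solved by a Neumann series. Between $L^2(B)$ and $L^2(\Omega)$,
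in either direction, $G$ has Hilbert--Schmidt norm $O(T^{1/2})$. Taking
$U^{\rm in}=GF$ with $F\in L^2(B)$, we obtain
\[
 \|G_{\infty,K}-G\|_{\mathscr L(L^2(B))}\le CT^{1/2}T^{-3/2}T^{1/2}\to0 .
\]
Now take $U^{\rm in}=e^{iy\cdot\omega}$, which has norm $O(T)$ in $\mathcal H$.
Then $\|e-U^{\rm in}\|\le CT^{3/4}$, and so
\[
 v_{\infty,K}=U^{\rm in}+G\mathcal TU^{\rm in}+O(T^{-1/4})\quad\text{in }L^2(B).
\]

\emph{Single scattering.} By \eqref{e:radii} and \eqref{e:one}, up to a term
that tends to zero uniformly on $B$, the function $G\mathcal TU^{\rm in}$
equals
\[
 -\frac\gamma{T^2}\sum_q\frac{\zeta(|q|/T)}{(|q|/T)^{1/2}}
 (1+2\hat q\cdot\omega)e^{-iy\cdot\hat q}
 \Big(b(\hat q)+2|b(\hat q)|e^{i\phi(q)}+\overline{b(\hat q)}e^{2i\phi(q)}\Big).
\]
This expression is bounded uniformly in $T$ and $y$. Its first part is a
Riemann sum converging to $v_\beta(y)$. The other two parts have the form
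$T^{-2}\sum g(q/T)e^{ij\phi(q)}$, with $j\in\{1,2\}$ and $g$ continuous with
compact support in $\{q\cdot\omega>0\}$. There $\nabla\phi=\hat q+\omega$
satisfies $0<|j\nabla\phi|\le4<2\pi$. So the functions
$d_l=e^{ij\partial_l\phi}-1$, $l=1,2$, which are homogeneous of degree $0$,
have no common zero. We can write $g=g_1d_1+g_2d_2$ with $g_l$ continuous and
compactly supported. If $\mathbf e_l$ are the unit vectors, then
\[
 d_l(q)e^{ij\phi(q)}=e^{ij\phi(q+\mathbf e_l)}-e^{ij\phi(q)}+O(1/T).
\]
Summation by parts and the uniform continuity of $g_l$ show that these two
parts tend to zero. Thus $v_{\infty,K}\to e^{iy\cdot\omega}+v_\beta$ in
$L^2(B)$, and it remains to take $T$ large.
\end{proof}

\section{Shape dependence via a holomorphic decomposition}\label{s:pull}

From now on we write $z=y_1+iy_2=e^{t+i\theta}$.

\begin{definition}
For $R\ge e$ let $\Sigma_R=\{t\in\C:-3<\Re t<\log R,\ |\Im t|<1\}$. The space
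$X_R$ consists of the series $U=\sum_{n\in\Z}U_n(t)e^{in\theta}$, with $U_n$
holomorphic in $\Sigma_R$, for which
\[
 \|U\|_{X_R}=\sum_n\ \sup_{t\in\Sigma_R}|U_n(t)|\,e^{|n|(\Re t+3)}<\infty .
\]
The space $X^1_R$ consists of those $U$ with $U,U_t,U_\theta\in X_R$, with the
sum of the three norms. We put $X=X_e$ and $X^1=X_e^1$.
\end{definition}

Since $\Re t+3>0$, these are Banach algebras. For real $t$ their elements are
real analytic functions on the annulus $e^{-3}<|y|<R$. Complex conjugation of
these functions corresponds to the isometry $U\mapsto U^\sharp$ given by
$U_n^\sharp(t)=\overline{U_{-n}(\bar t)}$. We call $U$ \emph{real} if
$U^\sharp=U$.

We first place regular and outgoing solutions in these spaces.

\begin{lemma}\label{l:hol}
If $g$ is bounded and holomorphic on $\{y\in\C^2:|y|<4e^3R^2\}$, then
$g\in X^1_R$ and $\|g\|_{X^1_R}\le C_R\sup|g|$. In particular,
$m_L^{s}\to1$ for every $s\in\R$ and $Q_L\to0$ in $X_R^1$ as $L\to\infty$.
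\end{lemma}

\begin{proof}
For $t\in\Sigma_R$ and $|\Im\theta|\le\log(2e^3R)$, the point
$y=e^t(\cos\theta,\sin\theta)$ satisfies $|y|\le2e^3R^2$. Shifting the contour
in $\theta$ gives $|g_n(t)|\le(2e^3R)^{-|n|}\sup|g|$. Hence
$\|g\|_{X_R}\le3\sup|g|$. By Cauchy's estimates the same argument applies to
$g_t$ and $g_\theta$.
\end{proof}

We fix $\Lambda=4e^5$.

\begin{lemma}\label{l:reg}
Let $B_0=\{|y|<5\Lambda\}$. For large $L\le\infty$, solutions of $\LL_Lw=0$ in
$B_0$ satisfy $\|w\|_{X^1}\le C\|w\|_{L^2(B_0)}$, with $C$ independent of $L$.
If $L_j\to\infty$, $\LL_{L_j}w_j=0$ in $B_0$, and $w_j$ converges in $L^2(B_0)$
to a Herglotz wave, then it converges in $X^1$.
\end{lemma}

\begin{proof}
The lift of $w$ solves the Helmholtz equation in the ball of $\R^N$ with radius
$5\Lambda$ and center $(L,0,\dots,0)$, or center $0$ if $L=\infty$. We move the
center to the origin. Interior estimates bound the lift and its gradient on
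$|x|=4\Lambda$ by $C\|w\|_{L^2(B_0)}$. For real $|\tilde x|=4\Lambda$ and
complex $|x|\le2\Lambda$ we have
\[
 \Re\sum_l(x_l-\tilde x_l)^2\ge(4\Lambda-|\Re x|)^2-|\Im x|^2\ge c>0 .
\]
So Green's formula extends the lift holomorphically to the complex ball
$|x|<2\Lambda$, with a uniform bound. Restricting to the $(x_1,x_N)$-plane
extends $w$ to $|y|<2\Lambda$. The first claim now follows from Lemma
\ref{l:hol}. In the second claim, Montel's theorem and the identity theorem
give uniform convergence on $|y|\le\Lambda$, and we apply Lemma \ref{l:hol}
again.
\end{proof}

Put $h_\mu(t)=H_\mu(e^t)/H_\mu(1)$ and $\lambda_\mu=h_\mu'(0)$. The power
series of $H_\mu$ shows that $e^{\mu t}h_\mu(t)\to1$ locally uniformly in
$t\in\C$ as $\mu\to\infty$ through the integers. Together with the Wronskian
relation $\Im\big(\overline{H_\mu(1)}H_\mu'(1)\big)=2/\pi$, this gives
\begin{equation}\label{e:lam}
 \lambda_\mu=-\mu+o(1),\qquad \lambda_\mu\ne0,\qquad
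 \Im\frac1{\lambda_\mu}=-\frac2{\pi|H_\mu'(1)|^2}.
\end{equation}
It also shows that
\begin{equation}\label{e:S}
 S_\infty a=\sum_n a_n\frac{e^{-3|n|}}{1+|n|}\,h_{|n|}(t)e^{in\theta}
\end{equation}
defines a bounded operator from $\ell^1(\Z)$ to $X^1_R$ for every $R$. The
function $S_\infty a$ is an outgoing solution of the Helmholtz equation in
$|y|>e^{-3}$, being a locally uniform limit of such solutions.

\begin{lemma}\label{l:sing}
Fix $R$. For large $L$ there are $S_L\in\mathscr L(\ell^1(\Z),X^1_R)$ such that
$\LL_LS_La=0$ in $e^{-3}<|y|<R$, and $S_L\to S_\infty$ in norm as $L\to\infty$.
\end{lemma}

\begin{proof}
We construct a bounded right inverse $\mathcal E$ of $\Delta+1$ on $X^1_R$. Let
$\mu=|n|$ and write $U_n=e^{-\mu(t+3)}W$ and $g_n=e^{-\mu(t+3)}F$. The equation
$(\Delta+1)U=g$ becomes $W''-2\mu W'=e^{2t}(F-W)$. We solve it in the form
\[
 W(t)=\int_{\log R}^tk_\mu(t-s)e^{2s}\big(F(s)-W(s)\big)\,ds,\qquad
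 k_\mu(\tau)=\int_0^\tau e^{2\mu\sigma}d\sigma,
\]
integrating along the segment. There $\Re(t-s)\le0$, so $|k_\mu|\le|t-s|$ and
$|k_\mu'|\le1$. Picard iteration gives a holomorphic solution with
$\sup|W|+\sup|W'|\le C_R\sup|F|$, where $C_R$ is independent of $\mu$. Summing
over $n$, we get
$\|\mathcal Eg\|_{X^1_R}\le C(\|g\|_{X_R}+\|g_\theta\|_{X_R})$. In view of
\eqref{e:L} and Lemma \ref{l:hol} we can take
$S_L=m_L^{-1/2}(I+\mathcal EQ_L)^{-1}S_\infty$.
\end{proof}

We now restrict elements of $X$ to a variable curve. The usual pullback
$U\mapsto U(\psi(\theta),\theta)$ sends $z^{-p}$ to
$e^{-p\psi(\theta)}e^{-ip\theta}$. The factor $e^{-p\psi}$ is in general
unbounded in $p$, and even the derivative at $\psi=0$ loses one order. We
therefore decompose
\begin{equation}\label{e:dec}
 U=\sum_{n<0}\big(U_n(t)e^{|n|t}\big)z^{-|n|}
 +\sum_{n\ge0}\big(U_n(t)e^{nt}\big)\bar z^{\,-n}.
\end{equation}
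For a harmonic function bounded at infinity the coefficients in parentheses are
constant, and the two sums are its holomorphic and antiholomorphic potentials.
When $t$ varies, we keep $z$ fixed in the first sum and replace $\bar z$ by
$e^{2t}/z$ in the second. This gives
\[
 \widehat U(z,t)=\sum_nU_n(t)e^{-nt}z^n,\qquad
 \widehat U(z,\log|z|)=U\ \text{at the point }z .
\]
Let $A$ be the Banach algebra of Laurent series $g=\sum g_nz^n$ with norm
$\sum_{n<0}|g_n|e^{3|n|}+\sum_{n\ge0}|g_n|e^n$. Its elements are holomorphic in
$e^{-3}<|z|<e$, and are bounded there by their norm.

\begin{theorem}\label{t:pull}
The pullback $\Pi(U,\psi)(z)=\widehat U(z,\psi(z))$ is a holomorphic mapping
from $X\times\{\psi\in A:\|\psi\|<1\}$ to $A$.
\end{theorem}

\begin{proof}
Let $c_n$ be the $n$-th summand in $\|U\|_X$, and let $|t|<1$. The norm in $A$
of $U_n(t)e^{-nt}z^n$ is at most $c_n$ for $n<0$. For $n\ge0$ it is at most
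$c_ne^{-2n(\Re t+1)}\le c_n$. Thus $t\mapsto\widehat U(\cdot,t)$ is a
holomorphic function from the unit disc to $A$, bounded by $\|U\|_X$. Its
Taylor coefficients $C_lU$ depend linearly on $U$ and satisfy
$\|C_lU\|_A\le\|U\|_X$. Hence $\Pi(U,\psi)=\sum_l(C_lU)\psi^l$ is a convergent
power series.
\end{proof}

\section{Differentiability of the Neumann condition}\label{s:neu}

The reference field is $U^0=Z(t)e^{i\theta}$, where
\[
 Z''=(1-e^{2t})Z,\qquad Z(0)=1,\quad Z'(0)=0 .
\]
The function $Z$ is real for real $t$, with $Z''(0)=0$ and $Z'''(0)=-2$.
Explicitly,
\[
 Z(t)=\frac\pi{2i}\big(H_1'(1)J_1(e^t)-J_1'(1)H_1(e^t)\big).
\]
Therefore
\begin{equation}\label{e:U0}
 U^0=v^0+S_\infty a^0,\qquad v^0=\frac\pi{2i}H_1'(1)J_1(|y|)e^{i\theta},
\end{equation}
where $v^0$ is a Herglotz wave and $a^0$ is supported at $n=1$.

No energy crosses a sound-hard curve. We therefore look for such curves among
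the level lines of the stream function of the energy flux. For $P,Q\in X$ put
$\langle P,Q\rangle=(P^\sharp Q-PQ^\sharp)/2i$. This is a real element of $X$,
equal to $\Im(\overline PQ)$ at real points. For $U\in X^1$ and real $m\in X$
we define real elements of $X$ by
\begin{gather*}
 f=\langle U_t,U_\theta\rangle,\qquad j=m\langle U,U_t\rangle,\qquad
 l=m\langle U,U_\theta\rangle,\\
 \Psi_0(t)=\int_0^tl_0(s)\,ds,\qquad \Psi_n=-\frac{j_n}{in}\quad(n\ne0).
\end{gather*}
They are continuous polynomials of $(U,m)$ over $\R$. At $(U^0,1)$ we have
$f=ZZ'$, $j=0$ and $\Psi=\int_0^tZ^2$.

At this point $\Pi(\Psi,0)=0$, and $\partial_\psi\Pi(\Psi,0)$ is the identity of
$A$. By Theorem \ref{t:pull} and the implicit function theorem, for $(U,m,c)$
near $(U^0,1,0)$, with $c\in\R$, the equation $\Pi(\Psi,\psi)=c$ has a unique
small solution $\psi\in A$. The mapping
\[
 \ff(U,m,c)=\Pi(f,\psi)\in A
\]
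is real analytic. For the same parameters, the real equation $\Psi(t,\theta)=c$
defines an analytic Jordan curve $\Gamma(U,m,c)$ near the unit circle. It is a
graph $t=\varphi(\theta)$, on which $\Psi_t>0$ and $U\neq0$. Finally we define
\[
 \mathsf P:A\to\ell^1(\mathbb N)\times\R,\qquad
 \mathsf Pg=\big((e^{3p}g_{-p})_{p\ge1},\ \Re g_0\big).
\]

\begin{lemma}\label{l:crit}
Let $(U,m,c)$ be close to $(U^0,1,0)$, and let $\Div(m\nabla U)+mU=0$ in
$e^{-3}<|y|<e$. If $j_0(0)=0$ and $\mathsf P\ff(U,m,c)=0$, then
$\partial_\nu U=0$ on $\Gamma=\Gamma(U,m,c)$.
\end{lemma}

\begin{proof}
On a fixed small disc about $t=0$ we have
$|\partial_t\widehat\Psi(z,t)-1|<\frac12$, so $\widehat\Psi(z,\cdot)$ is
injective there. For $z\in\Gamma$, both $t=\log|z|$ and $t=\psi(z)$ lie in this
disc and solve $\widehat\Psi(z,t)=c$. They are therefore equal, and $\ff=f$ on
$\Gamma$. In particular $\ff$ is real on $\Gamma$. By assumption $\ff$ is
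holomorphic in $|z|<e$, so it is a real constant. This constant is
$\Re\ff_0=0$. Thus $f=0$ on $\Gamma$.

The differential equation gives $j_t+l_\theta=0$. Hence $j_0\equiv0$, and then
$\Psi_\theta=-j$ and $\Psi_t=l$. If $\tau$ is the positively oriented unit
tangent to $\Gamma$, this means that
\[
 m\Im(\overline U\partial_\nu U)=-\partial_\tau\Psi=0,\qquad
 m\Im(\overline U\partial_\tau U)=\partial_\nu\Psi\ne0 .
\]
The first identity gives $\partial_\nu U=\sigma U$ with a real function
$\sigma$. Consequently
\[
 0=e^{-2t}f=\Im(\overline{\partial_\nu U}\,\partial_\tau U)
 =\sigma\Im(\overline U\partial_\tau U),
\]
and the second identity gives $\sigma=0$.
\end{proof}

We want the Neumann condition on the two levels $c\pm\varepsilon$ at once.
Omitting the arguments $U$ and $m$, we put
\begin{gather*}
 \ff^{\rm ev}=\tfrac12\big(\ff(c+\varepsilon)+\ff(c-\varepsilon)\big),\qquad
 \ff^{\rm od}=\tfrac12\int_{-1}^1\partial_c\ff(c+s\varepsilon)\,ds,\\
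 \NN(U,m,c,\varepsilon)=\big(\mathsf P\ff^{\rm ev},\ \mathsf P\ff^{\rm od},\
 j_0(0)\big)\in\big(\ell^1(\mathbb N)\times\R\big)^2\times\R .
\end{gather*}
The mapping $\NN$ is real analytic and even in $\varepsilon$. Since
$\ff(c\pm\varepsilon)=\ff^{\rm ev}\pm\varepsilon\ff^{\rm od}$, the equation
$\NN=0$ implies $\mathsf P\ff(c\pm\varepsilon)=0$. Since $ZZ'=-t^2+O(t^3)$, we
have $\NN(U^0,1,0,0)=0$.

\begin{lemma}\label{l:lin}
The derivative of $(a,c)\mapsto\NN(U^0+S_\infty a,1,c,0)$ at $(0,0)$ is an
isomorphism of real Banach spaces from $\ell^1(\Z)\times\R$ onto
$(\ell^1(\mathbb N)\times\R)^2\times\R$.
\end{lemma}

\begin{proof}
A dot denotes the derivative in the direction $(a,\dot c)$. Write
$w=S_\infty a=e^{i\theta}(\alpha+i\beta)$ with $\alpha$ and $\beta$ real. Then
\[
 \dot f=Z\alpha_t+Z'(\alpha+\beta_\theta),\qquad
 \dot\jmath=Z\beta_t-Z'\beta .
\]
At $t=0$ this gives $\dot f=\alpha_t$, $\dot f_t=\alpha_{tt}$ and
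$\dot\jmath=\beta_t$. For $\varepsilon=0$ we have $\ff^{\rm ev}=\ff$ and
$\ff^{\rm od}=\partial_c\ff=\partial_t\widehat f(z,\psi)\,\partial_c\psi$. At
the reference point, $\partial_c\psi=1$, $(ZZ')'(0)=0$ and $(ZZ')''(0)=-2$.
Moreover $\dot\psi=\dot c-\dot\Psi$, and the $t$-derivative at fixed $z$ is
$\partial_t+i\partial_\theta$. Therefore, with $t=0$ and $z=e^{i\theta}$,
\begin{equation}\label{e:der}
 \dot\ff^{\rm ev}=\alpha_t,\qquad
 \dot\ff^{\rm od}=\alpha_{tt}+i\alpha_{t\theta}+2\dot\Psi-2\dot c .
\end{equation}
We also have $w_n'(0)=\lambda_{|n|}w_n(0)$ and $w_n''(0)=(n^2-1)w_n(0)$.

The three scalar components of $\dot\NN$ are thus $\Re(\lambda_1w_1(0))$,
$-2\dot c$ and $\Im(\lambda_1w_1(0))$. They depend bijectively on
$(a_1,\dot c)$.

For $p\ge1$ put $\xi=w_{1-p}(0)$ and $\eta=\overline{w_{1+p}(0)}$. At $t=0$ we
have $2\alpha_{-p}=\xi+\eta$, $2i\beta_{-p}=\xi-\eta$ and
$\dot\Psi_{-p}=-i\beta_{-p}'/p$. The coefficients of $z^{-p}$ in \eqref{e:der}
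are
\begin{align*}
 A_p&=\tfrac12\big(\lambda_{p-1}\xi+\overline{\lambda_{p+1}}\,\eta\big),\\
 B_p&=\tfrac12(p^2-2p)\xi+\tfrac12(p^2+2p)\eta+pA_p
 -\tfrac1p\big(\lambda_{p-1}\xi-\overline{\lambda_{p+1}}\,\eta\big).
\end{align*}
Let $M_p$ be the matrix that sends $(\xi,\eta)$ to $(A_p,B_p)$. By
\eqref{e:lam},
\begin{equation}\label{e:lim}
 \frac1pM_p\longrightarrow\frac12\begin{pmatrix}-1&-1\\-1&1\end{pmatrix}
 \qquad(p\to\infty).
\end{equation}

Each $M_p$ is invertible. Indeed, suppose that $A_p=0$ and put
$s=\lambda_{p-1}\xi=-\overline{\lambda_{p+1}}\,\eta$. Then $B_p=s\,d_p/2$, where
\[
 d_p=\frac{p^2-2p}{\lambda_{p-1}}-\frac{p^2+2p}{\overline{\lambda_{p+1}}}
 -\frac4p,\qquad
 \Im d_p=-\frac2\pi\Big(\frac{p^2-2p}{|H_{p-1}'(1)|^2}
 +\frac{p^2+2p}{|H_{p+1}'(1)|^2}\Big).
\]
For $p\ge2$ the imaginary part is negative. For $p=1$ it vanishes only if
$|H_2'(1)|^2=3|H_0'(1)|^2$. The recurrence relations give $H_0'(1)=-H_1(1)$ and
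$H_2'(1)=2H_0(1)-3H_1(1)$. By \cite[Table 9.1]{AS}, to three decimals,
\[
 H_0(1)=0.765+0.088\,i,\qquad H_1(1)=0.440-0.781\,i .
\]
So $|H_0'(1)|<1$ and $|H_2'(1)|>2$. Hence $d_p\ne0$ for all $p$, and
$A_p=B_p=0$ forces $\xi=\eta=0$.

With \eqref{e:lim}, it follows that the matrices $M_p/p$ and their inverses are
uniformly bounded. By \eqref{e:S},
\[
 e^{3p}\begin{pmatrix}A_p\\B_p\end{pmatrix}
 =\frac{M_p}p\begin{pmatrix}e^3\,a_{1-p}\\[2pt]
 e^{-3}\frac p{p+2}\,\overline{a_{1+p}}\end{pmatrix}.
\]
This is an isomorphism from $\ell^1(\Z\setminus\{1\})$ onto
$\ell^1(\mathbb N)^2$.
\end{proof}

\begin{theorem}\label{t:local}
Let $(v,S,m)\in X^1\times\mathscr L(\ell^1(\Z),X^1)\times X$ be sufficiently
close to $(v^0,S_\infty,1)$, with $m$ real. Assume that $v+Sa$ solves
$\Div(m\nabla U)+mU=0$ for every $a$. Then, for $\varepsilon$ near $0$, there
are $a(\varepsilon)=a(-\varepsilon)\in\ell^1(\Z)$ and curves
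$\Gamma_\varepsilon=\{t=\varphi(\theta,\varepsilon)\}$ such that $\varphi$ is
real analytic, $|\varphi|<1$, $\partial_\varepsilon\varphi>0$, and
\[
 \partial_\nu\big(v+Sa(\varepsilon)\big)=0\qquad
 \text{on }\Gamma_\varepsilon\cup\Gamma_{-\varepsilon}.
\]
\end{theorem}

\begin{proof}
By \eqref{e:U0} and Lemma \ref{l:lin}, the analytic implicit function theorem
applies to the equation $\NN(v+Sa,m,c,\varepsilon)=0$, with unknowns $(a,c)$
near $(a^0,0)$ and parameters $(v,S,m,\varepsilon)$. The solution is locally
unique, hence even in $\varepsilon$. Put $U_\varepsilon=v+Sa(\varepsilon)$ and
$\Gamma_\varepsilon=\Gamma(U_\varepsilon,m,c(\varepsilon)+\varepsilon)$. Lemma
\ref{l:crit} gives the boundary condition on $\Gamma_{\pm\varepsilon}$. Since
$U_\varepsilon$ and $c(\varepsilon)$ are even, differentiation of
$\Psi=c(\varepsilon)+\varepsilon$ gives
$\partial_\varepsilon\varphi(\theta,0)=1/\Psi_t>0$. The inequality persists for
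small $\varepsilon$.
\end{proof}

\section{The null space of the shape derivative}\label{s:main}

\begin{theorem}\label{t:main}
Consider Problem {\rm(N)} in any dimension $d\ge2$, or Problem {\rm(M)}. There
are obstacles $D(\varepsilon)$, $|\varepsilon|<\varepsilon_0$, with real
analytic boundaries and the following properties.
\begin{enumerate}
\item[(i)] One component depends analytically on $\varepsilon$, and its
boundary moves outward with everywhere positive normal velocity. The other
components are fixed.
\item[(ii)] $\FF(D(\varepsilon))=\FF(D(-\varepsilon))$ for all
$|\varepsilon|<\varepsilon_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B=\{|y|<7\Lambda\}$, and take $S_L$ from Lemma \ref{l:sing} with
$R=7\Lambda$. Let $\chi\in C_c^\infty(\{|y|<6\Lambda\})$ be equal to $1$ on
$B_0$. We apply Theorem \ref{t:mirror} to $B$, the wave $v^0$ of \eqref{e:U0},
and $\delta=1/n$. This gives mirrors $K_n$ and distances $L_n\ge n$, where we
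take $L_n=\infty$ if $d=2$. Write $v_n=v_{L_n,K_n}$ and $G_n=G_{L_n,K_n}$. For
$a\in\ell^1(\Z)$ put
\[
 F_na=[\LL_{L_n},\chi]S_{L_n}a,\qquad
 U^{(n)}(a)=v_n+\chi S_{L_n}a+G_nF_na .
\]
The function $U^{(n)}(a)$ solves $\LL_{L_n}U=0$ outside
$K_n\cup\{|y|\le e^{-3}\}$. It satisfies the Neumann condition on
$\partial K_n$, and $U^{(n)}(a)-U^{\inc}_{L_n}$ is outgoing. For
$e^{-3}<|y|<5\Lambda$ it equals
\[
 v_n+S^{(n)}a,\qquad\text{where}\quad S^{(n)}=S_{L_n}+G_nF_n .
\]

We claim that $(v_n,S^{(n)},m_{L_n})\to(v^0,S_\infty,1)$ in the norms of
Theorem \ref{t:local}. For $v_n$, $S_{L_n}$ and $m_{L_n}$ this follows from
Lemmas \ref{l:reg}, \ref{l:sing} and \ref{l:hol}. By Lemma \ref{l:sing} and
Theorem \ref{t:mirror}, we have in $\mathscr L(\ell^1(\Z),L^2(B))$
\[
 G_nF_n\longrightarrow G_\infty[\Delta,\chi]S_\infty=(1-\chi)S_\infty .
\]
The last identity holds because $S_\infty a$ is outgoing. The limit vanishes on
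$B_0$, where $G_nF_na$ solves the homogeneous equation. So $G_nF_n\to0$ in
$\mathscr L(\ell^1(\Z),X^1)$ by Lemma \ref{l:reg}, which proves the claim.

Fix $n$ so large that Theorem \ref{t:local} applies. Take the union of the
interior of $K_n$ and the bounded domain enclosed by $\Gamma_\varepsilon$. Let
$D(\varepsilon)$ be this set if $d=2$, and the body of revolution that it
generates if $d\ge3$. The planar set consists of Jordan domains with disjoint
closures, so the exterior is connected, and (i) holds. The single function
$U^{(n)}(a(\varepsilon))$ yields the solution of the scattering problem for
both $D(\varepsilon)$ and $D(-\varepsilon)$. This proves (ii).
\end{proof}

\begin{theorem}\label{t:cons}
Let $D=D(0)$ be the obstacle of Theorem {\rm\ref{t:main}}.
\begin{enumerate}
\item[(i)] The shape derivative $\FF'(D)$ is not injective, and $\FF$ is not
injective on any $C^\infty$-neighborhood of $D$.
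\item[(ii)] For Problem {\rm(N)} with $d\ge3$, the null space of $\FF'(D)$ has
infinite dimension.
\item[(iii)] For Problem {\rm(N)} with $d\ge3$, there is a family of Lipschitz
obstacles $D_s$, $0<s<\pi$, continuous in the Hausdorff distance and with
strictly increasing volume, on which $\FF$ is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the normal velocity at $\varepsilon=0$. It is positive on one
component of $\partial D$ and zero on the others. The function
$\varepsilon\mapsto\FF(D(\varepsilon))$ is even, so its derivative $\FF'(D)V$
at $0$ vanishes. The obstacles $D(\pm\varepsilon)$ are distinct for
$\varepsilon\ne0$ and converge smoothly to $D$. This proves (i).

Let $g\in C^\infty(S^{d-2})$ be real, and regard it as a function of $x'/|x'|$.
The total field $u$ is rotation invariant, so
$\nabla_\Gamma g\cdot\nabla_\Gamma u=0$. Hence $gV$ satisfies \eqref{e:ker}
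together with $V$. This proves (ii).

For (iii), fix $\varepsilon\in(0,\varepsilon_0)$. Let $\vartheta(x)$ be the
angle between $x'$ and $e_1$, and put
\[
 D_s=D(-\varepsilon)\cup\{x\in D(\varepsilon):\vartheta(x)<s\}.
\]
Its boundary consists of parts of $\partial D(\pm\varepsilon)$ and of the
hypersurface $\vartheta=s$, which meet at right angles. So $D_s$ is a Lipschitz
obstacle. The normal of $\{\vartheta=s\}$ is tangent to the orbits of the
rotations. Thus the total field of $D(-\varepsilon)$ has zero normal derivative
on all these parts. It is smooth up to the boundary, so it is the weak solution
for every $D_s$. The continuity and the monotonicity of the volume are clear.
\end{proof}

\subsection{Two incident waves}
The following elementary observation shows that, in the plane, the number of
plane waves needed for the injectivity of the derivative at every smooth
obstacle is exactly two.

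\begin{theorem}
Let $D\subset\R^2$ be a smooth sound-hard obstacle and let
$V\in C^\infty(\Gamma)$. If $\FF'(D)V=0$ for two different incident directions
$\omega_1,\omega_2$, then $V=0$.
\end{theorem}

\begin{proof}
Let $u_l=e^{ix\cdot\omega_l}+u_l^s$ be the total fields, and suppose that
$V\neq0$ on an arc. By \eqref{e:ker}, the functions $u_1$, $\overline{u_1}$ and
$u_2$ solve the same linear ordinary differential equation of second order on
this arc. So a nontrivial combination $c_1u_1+c_2\overline{u_1}+c_3u_2$
vanishes there, as does its normal derivative. By Holmgren's theorem it vanishes
in the whole exterior.

The scattered fields decay at infinity, so the same combination of the three
plane waves vanishes. This forces $c_1=0$, $\omega_2=-\omega_1$ and
$c_3=-c_2\ne0$. Hence $\overline{u_1^s}=u_2^s$, so that $u_1^s$ is both
outgoing and incoming. By Rellich's lemma $u_1^s=0$. The boundary condition
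then gives $\nu\cdot\omega_1=0$ on all of $\Gamma$, which is impossible for a
bounded obstacle.
\end{proof}

\section{Perspectives: Connected obstacles and vector fields}

For obstacles in the sense of \cite{CK}, neither the injectivity of the shape
derivative nor the local uniqueness theorem carries over from the Dirichlet to
the Neumann condition. A convergence theory for Newton-type methods with one
plane wave must therefore either restrict the class of sound-hard obstacles or
allow for a null space.

Our construction says nothing about connected obstacles, and in particular about
convex ones. The mirror cannot be attached to the moving component, because
Lemma \ref{l:crit} uses closed streamlines around that component.

In three-dimensional electromagnetism we have treated dipoles only. A plane wave
excites both potentials in the Helmholtz decomposition of the surface current,
even on a body of revolution. There are then more boundary equations than free
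functions, and Lemma \ref{l:lin} has no direct analogue. That case, the
dielectric problem of \cite{CL}, and the number of plane waves that guarantees
injectivity for $d\ge3$ are left open.

\end{document}
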